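\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\Orb}{{\mathcal O}}
\newcommand{\hh}{{\mathfrak h}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Mad}{\mathbf{Mad}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rema}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Joint orbits and the mixed Littlewood conjecture]{Joint orbits in the space of lattices and the rate in the mixed Littlewood conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

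\begin{abstract}
Let $|\cdot|_\D$ be the pseudo-absolute value attached to a bounded sequence $\D$, for instance the $p$-adic absolute value. We prove that, for all $x$ outside one set of Hausdorff dimension zero, the inequality $q\,|q|_\D\|qx\|\ll 1/\log Q$ has a solution $q\le Q$ for every large $Q$. This settles a problem of Badziahin and Velani. It adds a rate to the theorem of Einsiedler and Kleinbock on the mixed Littlewood conjecture, and the rate is best possible up to a factor $\log\log Q$. The result follows from a shrinking target theorem for the joint orbits of the $\times n$-map and the geodesic flow, whose proof uses no classification of invariant measures.
\end{abstract}

\maketitle

\section{Introduction}

A point $x$ of the circle $\TT$ has an orbit under the $\times n$-map. It also defines a lattice in the plane, which has an orbit under the geodesic flow. Rigidity theory predicts that these two kinds of orbit are seldom constrained at the same time. Einsiedler, Fishman and Shapira~\cite{EFS} found dense geodesic orbits in certain $\times n$-invariant fractals. Shi and Tseng~\cite{ST} showed that the points with a nondense $\times n$-orbit and a dense geodesic orbit form a set of full dimension. Both papers rest on the measure classification of Lindenstrauss~\cite{L}, and neither says how soon an orbit reaches a given target. We study this question for the two-parameter orbit that the two actions generate together. When the target is the cusp, it asks for the rate in the mixed Littlewood conjecture.

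Let $\D=(d_k)_{k\ge1}$ be a sequence of integers $d_k\ge2$. Put $D_0=1$, $D_k=d_1\cdots d_k$ and
\[
|q|_\D=\inf\{1/D_k: D_k\mid q\}.
\]
Write $\|x\|$ for the distance from a real number $x$ to $\ZZ$, and set
\[
\Mad^\lambda_\D=\Big\{x\in\RR:\ \liminf_{q\to\infty}\ q(\log q)^\lambda|q|_\D\|qx\|>0\Big\}.
\]
De Mathan and Teuli\'e~\cite{MT} conjectured that $\Mad^0_\D$ is empty. For bounded $\D$ and quadratic irrational $x$ they proved that $\liminf q\log q\,|q|_\D\|qx\|$ is finite. Einsiedler and Kleinbock~\cite{EK}, following~\cite{EKL} and using~\cite{L}, proved that $\dim\Mad^0_\D=0$ when $|\cdot|_\D$ is a $p$-adic absolute value. In the other direction, Badziahin and Velani~\cite{BV} proved that
\begin{equation}\label{eq:BV}
\dim\Big\{x:\ \liminf_{q\to\infty}\ q\log q\,\log\log q\,|q|_\D\|qx\|>0\Big\}=1 .
\end{equation}
For bounded $\D$ and $\lambda<1$ they conjectured that $\Mad^\lambda_\D$ is empty, and they posed as~[ML3] the problem of showing that it has dimension zero. They noted that even the bound $\dim\Mad^\lambda_\D<1$ was unknown for $0<\lambda<1$. We solve this problem in a stronger form.

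\subsection{Statement of results}

\begin{thm}\label{thm:main}
There is a set $\mathcal E\subset\RR$ of Hausdorff dimension zero such that, for every $x\notin\mathcal E$ and every bounded sequence $\D$,
\[
\limsup_{Q\to\infty}\ \Big(\log Q\cdot\min_{1\le q\le Q}q\,|q|_\D\|qx\|\Big)<\infty .
\]
\end{thm}

\begin{coro}\label{cor:ML3}
For every $x\notin\mathcal E$ and every bounded $\D$,
\[
\liminf_{q\to\infty}\ q\log q\,|q|_\D\|qx\|<\infty .
\]
In particular $\dim\Mad^\lambda_\D=0$ for all $\lambda<1$.
\end{coro}

\begin{proof}
This is clear for rational $x$. For irrational $x\notin\mathcal E$, the integer $q$ attaining the minimum in Theorem~\ref{thm:main} tends to infinity with $Q$, and $\log q\le\log Q$.
\end{proof}

Together with \eqref{eq:BV}, this shows that $\dim\Mad^\lambda_\D$ jumps from $0$ to $1$ at $\lambda=1$. Constant sequences give a statement about $\times n$-orbits.

\begin{coro}\label{cor:cf}
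Let $x\notin\mathcal E$ be irrational and let $n\ge2$. There is $c>0$ such that, for all large $N$, one of the numbers $x,nx,\dots,n^Nx$ has a partial quotient at least $cN$ among its first $N$ partial quotients.
\end{coro}

\begin{proof}
Take $\D=(n,n,\dots)$ and $Q=2^{N/3}$. We obtain $k\le N$ and $q'\le Q$ with $q'\|q'n^kx\|\ll1/N$. By Legendre's theorem, some convergent $p_i/q_i$ of $n^kx$ has $q_i\le Q$ and $q_i|q_in^kx-p_i|\ll1/N$. The next partial quotient is then $\gg N$, and $q_i\ge2^{(i-1)/2}$ gives $i<N$.
\end{proof}

We can also treat unbounded sequences.

\begin{thm}\label{thm:unb}
Let $\D$ be arbitrary and put $B(Q)=\max\{d_{k+1}:D_k\le Q\}$. For all $x$ outside a set of Hausdorff dimension zero,
\[
\min_{1\le q\le Q}q\,|q|_\D\|qx\|\ll_x\frac{\log B(Q)}{\log Q}\qquad\text{as }Q\to\infty .
\]
\end{thm}

For $D_k=(k+1)!$, for example, the bound is $\log\log Q/\log Q$.

These results come from a theorem about general targets. Let $G=\SL_2(\RR)$ and $\Gamma=\SL_2(\ZZ)$. Let $X=G/\Gamma$ be the space of unimodular lattices in $\RR^2$, with invariant probability measure $\mu_X$. Let $X(\varepsilon)$ be the set of lattices with no nonzero vector shorter than $\varepsilon$. Put
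\[
g_\tau=\begin{pmatrix}e^{\tau/2}&0\\0&e^{-\tau/2}\end{pmatrix},\qquad
u(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},
\]
and, for a positive integer $D$,
\[
h(x,D)=D^{-1/2}u(x)\diag(1,D)=g_{-\log D}\,u(Dx).
\]
The \emph{joint orbit} of $x\in\TT$ up to time $2N$ is
\[
\Orb_N(x,\D)=\{g_\tau h(x,D_k)\ZZ^2:\ k\ge0,\ \log D_k\le\tau\le 2N\}.
\]
For $\D=(n,n,\dots)$ it is a union of initial pieces of the geodesic orbits of $x,nx,n^2x,\dots$. Fix a right-invariant Riemannian metric on $G$ in which $u(s)$ is within $|s|$ of the identity. Let $U_r$ be the open ball of radius $r$ about the identity.

\begin{thm}\label{thm:dyn}
For all $\eta,\theta>0$ there is $K$ with the following property. Let $N>0$, $B\ge2$ and $0<r\le1$. Let $S$ be a set of at most $e^{N/K}$ integers, and let $O\subset X$ be a Borel set with
\[
\mu_X(O)\ge K r^{-\theta}\,\frac{\log B}{N}.
\]
Consider the set of $x\in\TT$ for which there is a sequence $\D$ such that
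\begin{enumerate}
\item[(i)] $D_k\in S$ and $d_{k+1}\le B$ whenever $D_k\le e^N$;
\item[(ii)] $\Orb_N(x,\D)$ is contained in $X(e^{-N/K})$ and does not meet $U_rO$.
\end{enumerate}
This set can be covered by at most $e^{\eta N}$ intervals of length $e^{-N}$.
\end{thm}

Taking small balls as targets gives density with a polynomial rate.

\begin{thm}\label{thm:dense}
The following holds for all $x$ outside a set of Hausdorff dimension zero. Let $\D$ be bounded and suppose that $\inf_q q^{1+\varepsilon}|q|_\D\|qx\|>0$ for every $\varepsilon>0$. Then for every $0<\lambda<1/3$ and every compact $\Omega\subset X$, we have $\Omega\subset U_{N^{-\lambda}}\Orb_N(x,\D)$ for all large integers $N$.
\end{thm}

\begin{rema}
We do not prove that $\mathcal E$ can be taken empty, and we do not compute $K$ in terms of $\eta$ and $\theta$. For Lebesgue almost every $x$, the critical exponent in the $p$-adic problem is $2$ rather than $1$; see~\cite{BHV}. Lower bounds for the logarithmic size of a nonempty exceptional set are given in~\cite{BPZ}. Qualitative results on the continued fraction patterns of the multiples of $x$, under an entropy hypothesis, are proved in~\cite{AG}.
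\end{rema}

\subsection{Ideas in the proof}
Suppose that exponentially many $x$ avoid the target. For fixed $\tau$, the lattices $g_\tau h(x,D_k)\ZZ^2$ form a path of Hecke neighbours. The whole path essentially determines $x$, so these paths have positive entropy. On a suitable short stretch of the path, the Hecke matrix joining the two ends is almost independent of the starting lattice, and the sets of starting and final lattices have almost the same size. Growth in $\SL_2(\RR)$ then forces the set of starting lattices to have almost full dimension at an exponentially small scale. On the other hand, each starting lattice has many Hecke neighbours whose geodesics all avoid the target. The spectral gap bounds the dimension of such lattices away from the maximum.

The growth result we use is the flattening lemma of Boutonnet, Ioana and Salehi Golsefidy~\cite{BISG}, which builds on~\cite{BG,dS}. The scheme of first raising dimension and then applying a spectral gap goes back to Bourgain and Gamburd~\cite{BG}, and it is used on homogeneous spaces in~\cite{LM,BH}. The analogous effective problem for $\times a$ and $\times b$ was treated in~\cite{BLMV}. Lemma~\ref{lem:count} is a count of Hecke returns of the kind found in~\cite{BL}. Section~\ref{sec:small} combines the expander walk estimate of~\cite{AKS} with the use of mixing to bound dimension, as in~\cite{Kad}.

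\section{Proof of Theorem~\ref{thm:dyn}}\label{sec:main}

We give the proof here, postponing Propositions~\ref{prop:lin}--\ref{prop:small} to Sections~\ref{sec:lin}--\ref{sec:small}. Matrices carry the Hilbert--Schmidt norm, and $|A|$ denotes the Haar measure of $A\subset G$.

Suppose that the theorem fails for some $\eta,\theta$. Then there is a sequence of counterexamples with $K\to\infty$. Since $N\ge K\log B$, we have $N\to\infty$ and $\log B=o(N)$. The symbol $o(N)$ and the phrase ``$N$ large'' refer to this sequence. Bounds written with $o(N)$ are uniform in $x$ and in the parameters $t,a,b,s$ below.

Choose an $\frac12e^{-N}$-separated set $Z$ of exceptional points with $e^{\eta N}\le\#Z\le2e^N$, represented in $[0,1)$. For each $x\in Z$ fix a sequence $\D$ satisfying (i) and (ii). Let $J=\lceil\sqrt K\rceil$. For $a\in[0,1]$ let $m_a$ be the largest $D_k$ not exceeding $e^{N\lfloor Ja\rfloor/J}$. The function $a\mapsto m_a$ has at most $(\#S)^{J+1}=e^{o(N)}$ possibilities. After replacing $Z$ by a subset of relative size $e^{-o(N)}$, we may assume that it does not depend on $x$. Note that
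\[
m_0=1,\qquad m_a\mid m_b\ \text{ for }a\le b,\qquad m_a\le e^{aN},\qquad \log m_a=aN+o(N).
\]

Let $t\in[1,\frac32]$. By (ii), the lattice $g_{tN}h(x,m_a)\ZZ^2$ has a basis of length $e^{o(N)}$. So we can choose $\sigma^t_a=\sigma_a^t(x)\in\Gamma$ such that
\[
y^t_a(x)=g_{tN}\,h(x,m_a)\,\sigma^t_a\qquad\text{satisfies}\qquad\|y_a^t(x)\|\le e^{o(N)} .
\]
For $a\le b$ put $\gamma^t_{a,b}=(y^t_a)^{-1}y^t_b$. Then $\|\gamma^t_{a,b}\|\le e^{o(N)}$ and
\begin{equation}\label{eq:M}
\gamma^t_{a,b}=(m_b/m_a)^{-1/2}M^t_{a,b},\qquad M^t_{a,b}=(\sigma^t_a)^{-1}\diag(1,m_b/m_a)\,\sigma^t_b .
\end{equation}
For $s\in[0,1]$ let $[y]_s$ be the matrix $y$ with its entries rounded down to multiples of $e^{-sN}$. We study the functions on $Z$ given by
\[
V(t,a,b,s)=\big(\gamma^t_{a,b},\,[y^t_a]_s\big).
\]
We write $V\succ V'$ if $V'$ takes at most $e^{o(N)}$ values on each fibre of $V$.

\begin{lem}\label{lem:det}
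\begin{enumerate}
\item[(a)] If two parameter vectors $p,p'$ are within $\xi$ of each other, then $V(p')$ takes at most $e^{O(\xi N)+o(N)}$ values on each fibre of $V(p)$.
\item[(b)] If $[a',b']\subset[a,b]$ and $s'\le s$, then $V(t,a,b,s)\succ V(t,a',b',s')$.
\item[(c)] $\gamma^1_{0,1}\succ x$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Write $y^{t'}_{a'}=g_{(t'-t)N}\,y^t_a\,\omega$. The matrix $\omega$ has norm at most $e^{O(\xi N)+o(N)}$. It becomes integral when multiplied by the square root of $\max(m_a/m_{a'},m_{a'}/m_a)$. Hence it takes at most $e^{O(\xi N)+o(N)}$ values. The same holds for the matrix $\omega'$ defined in this way from $b$ and $b'$. Since $\gamma^{t'}_{a',b'}=\omega^{-1}\gamma^t_{a,b}\omega'$, the claim follows.

(b) We omit $t$. For $c\in[a,b]$, \eqref{eq:M} gives $M_{a,c}\ZZ^2=M_{a,b}\ZZ^2+(m_c/m_a)\ZZ^2$. So $\gamma_{a,b}$ determines $\gamma_{a,c}$ up to right multiplication by an element of $\Gamma$, which must have norm at most $e^{o(N)}$. Thus $\gamma_{a,b}\succ\gamma_{a,c}$. Now use $\gamma_{a',b'}=\gamma_{a,a'}^{-1}\gamma_{a,b'}$ and $y_{a'}=y_a\gamma_{a,a'}$.

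(c) Take $t=1$ and let $\mathbf e=(1,0)^T$. The vector $y_1\sigma_1^{-1}\mathbf e=e^{N/2}m_1^{-1/2}\mathbf e$ has length $e^{o(N)}$. Therefore the integer vector $\sigma_1^{-1}\mathbf e$ takes at most $e^{o(N)}$ values. Since $M_{0,1}\sigma_1^{-1}\mathbf e=\sigma_0^{-1}\mathbf e$, we get $\gamma_{0,1}\succ\sigma_0^{-1}\mathbf e$. If $x$ and $x'$ give the same vector $\sigma_0^{-1}\mathbf e$, then $\sigma_0(x')\sigma_0(x)^{-1}=u(j)$ for an integer $j$. Hence
\[
y_0(x')y_0(x)^{-1}=u\big(e^N(x'-x+j)\big).
\]
This matrix has norm at most $e^{o(N)}$, so $\|x'-x\|\le e^{-N+o(N)}$. As $Z$ is separated, (c) follows.
\end{proof}

We next make the fibres of these functions uniform in size. Take a grid of mesh $N^{-1/5}$ in the parameter set; it has $O(N^{4/5})$ points. For each grid point $p$ and each $x\in Z$, record the integer part of the logarithm of the size of the $V(p)$-fibre through $x$. There are $e^{o(N)}$ possible records. Replace $Z$ by a largest subset on which the record is constant. Then
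\begin{equation}\label{eq:reg}
(\text{number of values of }V(p))\cdot(\text{largest fibre of }V(p))\le e^{o(N)}\,\#Z
\end{equation}
at the grid points, and hence for all $p$ by Lemma~\ref{lem:det}(a). We still have $\#Z\ge e^{\eta N-o(N)}$.

By Lemma~\ref{lem:det}(a) and the Arzel\`a--Ascoli argument, we may pass to a subsequence along which $N^{-1}\log\#V(p)(Z)$ converges uniformly to a Lipschitz function $f(p)$. By \eqref{eq:reg},
\begin{equation}\label{eq:count}
\#V(p)(Z')=e^{Nf(p)+o(N)}\qquad\text{whenever }Z'\subset Z,\ \ \#Z'\ge\tfrac12\#Z .
\end{equation}
Also by \eqref{eq:reg}, the Shannon entropy of $V(p)$ under the uniform measure on $Z$ is $Nf(p)+o(N)$. The bound on $\|y_a^t\|$ and Lemma~\ref{lem:det}(c) give
\begin{equation}\label{eq:f}
f(t,a,a,0)=0,\qquad f(1,0,1,0)\ge\eta .
\end{equation}

Given $\varepsilon>0$ and $0<\ell\le\frac12$, let $\mathcal G(\varepsilon,\ell)$ be the set of $(t,a)\in[1,\frac32]\times[0,1-\ell]$ with the following properties. The number $\hh=f(t,a,a+\ell,0)/\ell$ is at least $\eta/4$, and
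\begin{equation}\label{eq:lin}
\begin{split}
|f(t,a',b',s)-f(t,a',a',s)-\hh(b'-a')|&\le\varepsilon\ell,\\
|f(t,a',b',s)-f(t,b',b',s)-\hh(b'-a')|&\le\varepsilon\ell
\end{split}
\end{equation}
whenever $a\le a'\le b'\le a+\ell$ and $0\le s\le\ell$. This is a closed set, and it does not depend on $N$.

\begin{prop}\label{prop:lin}
There is $\mathfrak m>0$ such that, for every $\varepsilon>0$ and all sufficiently small $\ell$, the set $\mathcal G(\varepsilon,\ell)$ has area at least $\mathfrak m$.
\end{prop}

On $\PP^1(\mathbb C)$ we use the metric $\dist([v],[v'])=|\det(v,v')|/(|v||v'|)$. A real matrix $M$ with positive determinant distorts it by a factor of at most $\|M\|^2/\det M$. We call a probability measure $\nu$ on $G$ \emph{$(\kappa,\varepsilon)$-spread at scale $\delta$} if
\[
\nu\{\gamma:\dist(\gamma\zeta,\zeta')\le\r\]

\noindent is at most $\delta^{-\varepsilon}\rho^\kappa$ for all $\zeta,\zeta'\in\PP^1(\mathbb C)$ and all $\rho\ge\delta$; that is,
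\[
\nu\{\gamma:\dist(\gamma\zeta,\zeta')\le\rho\}\le\delta^{-\varepsilon}\rho^\kappa .
\]

\begin{prop}\label{prop:spread}
There is $\kappa\in(0,1]$ such that the following holds for every $\varepsilon\in(0,1)$, every sufficiently small $\ell$, and $N$ large. There are $(t,a)\in\mathcal G(\varepsilon,\ell)$ and $Z'\subset Z$ with $\#Z'\ge\frac12\#Z$ such that the uniform measure on the set $\gamma^t_{a,a+\ell}(Z')$ is $(\kappa,3\varepsilon)$-spread at scale $\delta=e^{-\ell N}$.
\end{prop}

\begin{prop}\label{prop:grow}
For $\kappa\in(0,1]$ and $c>0$ there is $\varepsilon_1\in(0,1)$ such that the following holds for all small $\delta$. Let $\nu$ be a probability measure on $\{g\in G:\|g\|\le\delta^{-\varepsilon_1}\}$ that is $(\kappa,\varepsilon_1)$-spread at scale $\delta$. Let $A,A'\subset G$ be nonempty bounded open sets with
\[
|AU_\delta|\le\delta^{-\varepsilon_1}|A|,\qquad|A'|\le\delta^{-\varepsilon_1}|A|,\qquad\int|A\gamma\cap A'|\,d\nu(\gamma)\ge\delta^{\varepsilon_1}|A| .
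\]
Then $|A|>\delta^c$.
\end{prop}

\begin{prop}\label{prop:small}
There is $c>0$, depending only on $\theta$, such that the following holds for every $\ell\in(0,\frac12]$ and $N$ large. With $\delta=e^{-\ell N}$, we have $|U_\delta\,y^t_a(Z)|\le\delta^c$ for all $t\in[1,\frac32]$ and $a\in[0,1-\ell]$.
\end{prop}

\subsection{Finishing the proof of Theorem~\ref{thm:dyn}}
Take $\kappa$ from Proposition~\ref{prop:spread}, $c$ from Proposition~\ref{prop:small}, and then $\varepsilon_1$ from Proposition~\ref{prop:grow}. Put $\varepsilon=\varepsilon_1/3$, fix a sufficiently small $\ell$, and let $N$ be large. Take $t,a,Z'$ from Proposition~\ref{prop:spread}, and put $b=a+\ell$ and $\delta=e^{-\ell N}$. Let $\nu$ be the uniform measure on $\Sigma=\gamma^t_{a,b}(Z')$, and let
\[
A=U_\delta\,y^t_a(Z'),\qquad A'=U_\delta\,y^t_b(Z').
\]

On matrices of norm $e^{o(N)}$, the right-invariant, left-invariant and entrywise distances agree up to factors $e^{o(N)}$. So $|AU_\delta|\le e^{o(N)}|A|$, and \eqref{eq:count} gives
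\[
|A|=\delta^3e^{Nf(t,a,a,\ell)+o(N)},\qquad|A'|=\delta^3e^{Nf(t,b,b,\ell)+o(N)},\qquad\#\Sigma=e^{N\hh\ell+o(N)} .
\]
Subtracting the two inequalities in \eqref{eq:lin}, we obtain $|A'|\le\delta^{-3\varepsilon}|A|$.

If $x\in Z'$ and $\gamma=\gamma^t_{a,b}(x)$, then $U_\delta\,y^t_a(x)\gamma\subset A\gamma\cap A'$. Therefore \eqref{eq:count} and \eqref{eq:lin} give
\[
\int|A\gamma\cap A'|\,d\nu(\gamma)\ge\frac{\delta^3e^{Nf(t,a,b,\ell)-o(N)}}{\#\Sigma}\ge\delta^{2\varepsilon}|A| .
\]
Since $\nu$ is carried by matrices of norm $e^{o(N)}$, Proposition~\ref{prop:grow} applies and gives $|A|>\delta^c$. This contradicts Proposition~\ref{prop:small}. \qed

\section{Proof of Theorems~\ref{thm:main}, \ref{thm:unb} and~\ref{thm:dense}}

We need the easy direction of the Dani correspondence.

\begin{lem}\label{lem:dani}
Let $0<\varepsilon\le1$. If $q\,|q|_\D\|qx\|\ge\varepsilon^2$ for all $1\le q\le e^{2N}$, then $\Orb_N(x,\D)\subset X(\varepsilon)$.
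\end{lem}

\begin{proof}
Let $D=D_k$ and $\log D\le\tau\le2N$. The vectors of $g_\tau h(x,D)\ZZ^2$ are
\[
D^{-1/2}\big(e^{\tau/2}(p+qx),\ e^{-\tau/2}q\big),\qquad p\in\ZZ,\quad q\in D\ZZ .
\]
The nonzero ones with $q=0$ have length at least $1$. If one with $q>0$ is shorter than $\varepsilon$, then $q\le e^\tau\le e^{2N}$. Multiplying its coordinates gives $q\,|q|_\D\|qx\|\le q|p+qx|/D<\varepsilon^2$, which is a contradiction.
\end{proof}

There are absolute constants $c_1,c_2>0$ such that, for $0<\varepsilon\le1$, the set $O_\varepsilon=X\setminus X(c_1\varepsilon)$ satisfies $U_1O_\varepsilon\cap X(\varepsilon)=\emptyset$ and $\mu_X(O_\varepsilon)\ge c_2\varepsilon^2$. Fix $\eta>0$ and let $K$ be given by Theorem~\ref{thm:dyn} with $\theta=1$.

Suppose that for each large integer $N$ we are given $B\ge2$ and a set $S$ with $\#S\le e^{N/K}$. Put $\varepsilon^2=K\log B/(c_2N)$. Let $E_N$ be the set of $x\in\TT$ for which some $\D$ satisfying (i) has $q\,|q|_\D\|qx\|\ge\varepsilon^2$ for all $1\le q\le e^{2N}$. If $\varepsilon>1$, then $E_N$ is empty. Otherwise Lemma~\ref{lem:dani} applies, and $\varepsilon\ge e^{-N/K}$ for large $N$. Theorem~\ref{thm:dyn}, with $r=1$ and $O=O_\varepsilon$, then covers $E_N$ by $e^{\eta N}$ intervals of length $e^{-N}$. Hence
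\[
\dim\big(\limsup_{N}E_N\big)\le\eta .
\]
Let $x$ lie outside this limsup set, and let $\D$ satisfy (i) for all large $N$. Taking $N=\lfloor\frac12\log Q\rfloor$, we find for large $Q$ that
\[
\min_{1\le q\le Q}q\,|q|_\D\|qx\|<\frac{K\log B}{c_2N}.
\]

For Theorem~\ref{thm:main}, fix an integer $B$. Let $S$ consist of the positive integers up to $e^N$ with no prime factor larger than $B$, so that $\#S\le(2N+1)^B$. Every $\D$ bounded by $B$ satisfies (i). The set of $x$ for which the conclusion fails for some such $\D$ therefore has dimension at most $\eta$. Let $\eta\to0$ and take the union over $B$.

For Theorem~\ref{thm:unb}, take $B=B(e^N)$ and $S=\{D_k:D_k\le e^N\}$, and let $\eta\to0$.

For Theorem~\ref{thm:dense} it suffices to treat countably many triples $(B,\lambda,\Omega)$, so fix one. Choose $\theta>0$ with $\lambda(3+\theta)<1$, and take $S$ as for Theorem~\ref{thm:main}. Put $r=N^{-\lambda}/3$ and cover $\Omega$ by $O(N)$ balls $O=U_rz$ with $z\in\Omega$. Each has measure $\gg r^3$, so Theorem~\ref{thm:dyn} applies to it for any $\eta>0$ and large $N$. The hypothesis on $x$ and Lemma~\ref{lem:dani} give $\Orb_N(x,\D)\subset X(e^{-N/K})$ for large $N$. If the joint orbit meets all the sets $U_rO$, then $\Omega\subset U_{N^{-\lambda}}\Orb_N(x,\D)$. So every exceptional $x$ lies in the limsup of sets covered by $O(Ne^{\eta N})$ intervals of length $e^{-N}$. Again let $\eta\to0$. \qed

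\section{Proof of Proposition~\ref{prop:lin}}\label{sec:lin}

Fix $t$ and omit it from the notation. Let $a_0\le a\le b$. By Lemma~\ref{lem:det}(b), the functions $V(a_0,b,s)$ and $(V(a_0,a,s),\gamma_{a,b})$ determine each other up to $e^{o(N)}$ choices. Writing $H$ for Shannon entropy, we get
\[
f(a_0,b,s)-f(a_0,a,s)=\lim\frac1NH\big(\gamma_{a,b}\mid V(a_0,a,s)\big).
\]
Conditioning on more information lowers entropy. So Lemma~\ref{lem:det}(b) also gives
\begin{equation}\label{eq:sub}
0\le f(a_0,b,s_0)-f(a_0,a,s_0)\le f(a,b,s)-f(a,a,s)\qquad(s\le s_0).
\end{equation}

For almost every $b\in(0,1)$ define
\[
\hh^+(b)=\sup\{\partial_bf(a_0,b,s_0):\ a_0\in[0,b)\cap\mathbb Q,\ s_0\in(0,1]\cap\mathbb Q\}.
\]
This function is measurable and takes values in $[0,C]$, where $C$ is a Lipschitz constant of $f$. Let $c$ be a Lebesgue point of $\hh^+$ at which all these derivatives exist. We claim that, uniformly for $c\le a\le b\le c+\ell$ and $0\le s\le\ell$,
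\begin{equation}\label{eq:plus}
f(a,b,s)-f(a,a,s)=\hh^+(c)(b-a)+o(\ell)\qquad\text{as }\ell\to0 .
\end{equation}

For the lower bound, fix rationals $a_0<c$ and $s_0>0$. Once $\ell\le s_0$, \eqref{eq:sub} shows that the left side is at least $\partial_bf(a_0,c,s_0)(b-a)+o(\ell)$. We may choose $a_0,s_0$ so that this derivative is as close to $\hh^+(c)$ as we wish. For the upper bound, the definition of $\hh^+$ gives
\begin{equation}\label{eq:int}
f(a,b,s)-f(a,a,s)\le\int_a^b\hh^+
\end{equation}
when $a$ and $s>0$ are rational, and hence always by continuity. As $c$ is a Lebesgue point, \eqref{eq:plus} follows.

The function $V(a,b,s)$ is also equivalent, up to $e^{o(N)}$ choices, to $(\gamma_{a,b},[y_b]_s)$. So the same argument applies with the two ends exchanged. For almost every $c$ it gives a number $\hh^-(c)$ with
\[
f(a,b,s)-f(b,b,s)=\hh^-(c)(b-a)+o(\ell)
\]
in the same range. Taking $s=0$ and using \eqref{eq:f}, we see that $\hh^-(c)=\hh^+(c)$. Consequently, for almost every $c$ with $\hh^+(c)>\eta/4$, the pair $(t,c)$ belongs to $\mathcal G(\varepsilon,\ell)$ for all small $\ell$.

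By \eqref{eq:f} and continuity, there is $t_0\in(0,\frac12]$ with $f(t,0,1,0)\ge\eta/2$ for $t\in[1,1+t_0]$. For these $t$, \eqref{eq:int} gives $\int_0^1\hh^+\ge\eta/2$. So $\{\hh^+>\eta/4\}$ has length at least $\eta/(4C)$. By Fatou's lemma, the proposition holds with $\mathfrak m=t_0\eta/(8C)$. \qed

\section{Proof of Proposition~\ref{prop:spread}}\label{sec:spread}

The \emph{height} of a point of $\PP^1(\mathbb Q)$ is the length of a primitive integer vector representing it. We first show that many Hecke matrices can approximately send one point to another only if they exactly send one rational point to another.

\begin{lem}\label{lem:count}
Let $R$ be large, $n\ge1$ and $\zeta,\zeta'\in\PP^1(\mathbb C)$. Let $\mathcal M$ be the set of integer matrices $M$ with
\[
\det M=n,\qquad\|M\|\le R,\qquad\dist(M\zeta,\zeta')\le R^{-30}.
\]
Then one of the following holds.
\begin{enumerate}
\item[(1)] $\#\mathcal M\le R^{o(1)}$, uniformly in $n,\zeta,\zeta'$.
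\item[(2)] There are $\xi,\xi'\in\PP^1(\mathbb Q)$ of height at most $R^4$, within $R^{-10}$ of $\zeta,\zeta'$ respectively, such that $M\xi=\xi'$ for all $M\in\mathcal M$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $v,v'$ be unit vectors representing $\zeta,\zeta'$. Write $\det(Mv,v')=\sum E_{ij}M_{ij}$, where $E$ is a complex matrix of rank one and norm one. This linear form is at most $R^{-29}$ in absolute value on $\mathcal M$.

Let $d$ be the dimension of the span of $\mathcal M$, and choose a basis $M_1,\dots,M_d$ from $\mathcal M$. These matrices span a parallelepiped of volume at least $1$. So the orthogonal projection of $E$ to their complex span has norm $O(R^{d-1}R^{-29})=O(R^{-26})$. In particular $d\le3$. If $d\le1$, then $\#\mathcal M\le2$.

Suppose that $d=3$. There is a nonzero integer matrix $F$ orthogonal to $\mathcal M$ with $\|F\|\ll R^3$. The matrix $F/\|F\|$ is within $O(R^{-26})$ of a multiple of $E$. Hence $|\det F|\ll R^{-20}$, and so $\det F=0$. Therefore $\sum F_{ij}M_{ij}=\det(Mv_0,v_0')$ for integer vectors $v_0,v_0'$ of length $O(R^3)$. Comparing the row and column spaces of $E$ and $F$, we see that $[v_0]$ and $[v_0']$ are within $O(R^{-26})$ of $\zeta$ and $\zeta'$. This gives (2).

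Suppose that $d=2$, and write $\det(\alpha M_1+\beta M_2)=n\alpha^2+\tau\alpha\beta+n\beta^2$. By Cramer's rule there is an integer $1\le m\ll R^2$ such that each $M\in\mathcal M$ has the form $(\alpha M_1+\beta M_2)/m$ with integers $\alpha,\beta=O(R^2)$. These satisfy
\[
(2n\alpha+\tau\beta)^2-(\tau^2-4n^2)\beta^2=4n^2m^2 .
\]
If $\tau^2\ne4n^2$, this equation has $R^{o(1)}$ such solutions. When $\tau^2-4n^2$ is a square, this is the divisor bound. Otherwise, in $\mathbb Q(\sqrt{\tau^2-4n^2})$ there are $R^{o(1)}$ ideals of norm $4n^2m^2$, and each has $O(\log R)$ generators whose conjugates have size $R^{O(1)}$. This gives (1).

Finally, suppose that $\tau=\pm2n$. Then $F=M_1\mp M_2$ has rank one, and $\det(M+F)=\det M$ for $M\in\mathcal M$. The last identity says that $M$ maps $\xi=\ker F$ to $\xi'=\operatorname{im}F$. These points have height at most $2R$, and
\[
\|F\|\,\dist(\zeta,\xi)\dist(\zeta',\xi')=|\det(Fv,v')|\le2R^{-29}.
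\]
So one of the two distances is $O(R^{-14})$. Applying $M_1$ or its inverse shows that the other is $O(R^{-12})$. This gives (2).
\end{proof}

Next we show that, for most times $t$, the second alternative cannot persist along a whole stretch of the path.

\begin{lem}\label{lem:para}
Fix $0<\varepsilon_0\le1/200$ and $\ell\in(0,\frac12]$, and let $N$ be large. For $x\in Z$ and $a\in[0,1-\ell]$ there is a Borel set $I(x,a)\subset[1,\frac32]$ of length at most $300\varepsilon_0$, depending on $a$ only through $(m_a,m_{a+\ell})$, with the following property. If $t\notin I(x,a)$, then $\gamma^t_{a,a+\ell}(x)$ does not map any rational point of height at most $e^{\varepsilon_0\ell N}$ to another such point, or to itself.
\end{lem}

\begin{proof}
Put $n=m_{a+\ell}/m_a=e^{\ell N+o(N)}$ and $h=h(x,m_a)$. Let $I(x,a)$ be the set of $t$ for which some primitive $w=(w_1,w_2)\in\ZZ^2$ satisfies
\begin{equation}\label{eq:w}
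\gcd(w_2,n)\ge n^{1/3},\qquad|g_{tN}hw|\le e^{2\varepsilon_0\ell N}.
\end{equation}

Suppose that $M^t_{a,a+\ell}v'=jv$ with $v,v'$ primitive of length at most $e^{\varepsilon_0\ell N}$. Then $j$ is a nonzero integer, and $|j|\le n^{1/2}e^{\varepsilon_0\ell N+o(N)}\le n^{2/3}$. Put $w=\sigma_a^tv$. By \eqref{eq:M}, $n$ divides $jw_2$. Also $g_{tN}hw=y^t_av$. So \eqref{eq:w} holds, and $t\in I(x,a)$.

It remains to bound the length of $I(x,a)$. Suppose that one vector $w$ satisfies \eqref{eq:w} at times $t<t'$. At the midpoint of $[t,t']$, its image has length at most $2e^{2\varepsilon_0\ell N-(t'-t)N/4}$. By (ii) this is at least $e^{-o(N)}$, so $t'-t\le9\varepsilon_0\ell$.

Now suppose that four pairwise nonparallel vectors satisfy \eqref{eq:w} at times lying in an interval of length $\ell/20$. Let $n_1,\dots,n_4$ be the corresponding values of $\gcd(w_2,n)$. Since
\[
n\ge\operatorname{lcm}(n_1,\dots,n_4)\ge\frac{n_1n_2n_3n_4}{\prod_{i<j}\gcd(n_i,n_j)},
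\]
some $\gcd(n_i,n_j)$ is at least $n^{1/18}$. It divides the determinant of the two corresponding vectors, which is nonzero. But by \eqref{eq:w} that determinant has absolute value at most $e^{(4\varepsilon_0+1/40)\ell N}<n^{1/18}$, a contradiction.

So each interval of length $\ell/20$ meets $I(x,a)$ in a set of length at most $27\varepsilon_0\ell$. At most $11/\ell$ such intervals are needed to cover $[1,\frac32]$.
\end{proof}

We can now prove the proposition. Put
\[
\varepsilon_0=\min\Big(\frac1{200},\frac{\mathfrak m}{600}\Big),\qquad k_0=\Big\lceil\frac4{\varepsilon_0}\Big\rceil,\qquad\kappa=\min\Big(1,\frac\eta{8k_0}\Big).
\]
By Proposition~\ref{prop:lin}, Lemma~\ref{lem:para} and Fubini's theorem, there is $(t,a)\in\mathcal G(\varepsilon,\ell)$ such that
\[
Z'=\{x\in Z:t\notin I(x,a)\}
\]
contains at least half of $Z$. We omit $t$ and put $b=a+\ell$. Let $\nu$ be the uniform measure on $\Sigma=\gamma_{a,b}(Z')$, so that $\#\Sigma=e^{N\hh\ell+o(N)}$.

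Fix $\zeta,\zeta'$ and write $\rho=\delta^v$. The required bound is trivial if $v\le\varepsilon$, so assume $\varepsilon<v\le1$. Put $k=\lceil k_0/v\rceil$, which is bounded independently of $N$. Let $R=\delta^{-1/k}$ and $a_i=a+i\ell/k$. Then $\rho\le R^{-31}$ and $R^4\le e^{\varepsilon_0\ell N}$.

Let $x\in Z'$ satisfy $\dist(\gamma_{a,b}(x)\zeta,\zeta')\le\rho$. For $0\le i\le k$ put
\[
\zeta_i=\gamma_{a_i,b}\,\zeta,\qquad\zeta_i'=\gamma_{a,a_i}^{-1}\,\zeta' .
\]
These two points are within $\rho e^{o(N)}\le R^{-30}$ of each other. For $1\le i\le k$ the matrix $M_i=M_{a_{i-1},a_i}$ has norm at most $R$ and maps $\zeta_i$ to $\zeta_{i-1}$. So it belongs to the set $\mathcal M_i$ of Lemma~\ref{lem:count} defined by the determinant $m_{a_i}/m_{a_{i-1}}$ and the pair $(\zeta_i,\zeta'_{i-1})$. The set $\mathcal M_i$ depends on $x$ only through $\gamma_{a,a_{i-1}}$ and $\gamma_{a_i,b}$.

Suppose that alternative (2) holds for every $\mathcal M_i$. Then $M_i\xi_i=\xi'_{i-1}$, where $\xi_i$ and $\xi'_{i-1}$ have height at most $R^4$ and lie within $R^{-10}$ of $\zeta_i$ and $\zeta'_{i-1}$. Distinct points of height at most $R^4$ are at least $R^{-8}$ apart. Hence $\xi_i=\xi_i'$ for $0<i<k$, and so $\gamma_{a,b}\,\xi_k=\xi_0'$. This contradicts $x\in Z'$.

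Therefore $\#\mathcal M_i\le e^{o(N)}$ for some $i$. For this $i$, the matrix $\gamma_{a,b}(x)$ is determined by $\gamma_{a,a_{i-1}}$ and $\gamma_{a_i,b}$ up to $e^{o(N)}$ choices. By \eqref{eq:count}, \eqref{eq:f} and \eqref{eq:lin}, that pair takes at most
\[
\exp\big(N\hh\ell(1-1/k)+2N\varepsilon\ell+o(N)\big)
\]
values. Sum over $i$ and divide by $\#\Sigma$. Since $\hh\ge\eta/4$ and $k\le2k_0/v$, we obtain
\[
\nu\{\gamma:\dist(\gamma\zeta,\zeta')\le\rho\}\le\delta^{\hh/k-3\varepsilon}\le\delta^{-3\varepsilon}\rho^\kappa .\qed
\]

\section{Proof of Proposition~\ref{prop:grow}}\label{sec:grow}

We may work in $\PSL_2(\RR)$, since this changes the measures of all the sets involved by factors of at most $2$. Let $P_\delta$ be the indicator function of the $\delta$-ball about the identity, normalized to have integral one. A different choice of metric changes the norms $\|\sigma*P_\delta\|_2$ only by bounded factors. We use the following result, in which neighbourhoods are taken in the adjoint representation.

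\begin{thm}[{\cite[Lemma~4.1]{BISG}}]\label{thm:flat}
For $\alpha,\kappa>0$ there is $\beta>0$ such that the following holds for all small $\delta$. Let $\sigma$ be a symmetric probability measure on $\PSL_2(\RR)$, supported on elements of norm at most $\delta^{-\beta}$, with $\|\sigma*P_\delta\|_2\ge\delta^{-\alpha}$. Suppose that, for every $\rho\ge\delta$, the $\rho$-neighbourhood of each proper closed connected subgroup has $\sigma*\sigma$-measure at most $\delta^{-\beta}\rho^\kappa$. Then
\[
\|\sigma*\sigma*P_\delta\|_2\le\delta^\beta\|\sigma*P_\delta\|_2 .
\]
\end{thm}

Put $\alpha=c/4$, take the corresponding $\beta$, and let $k=2^{\lceil2/\beta\rceil}$. We choose $\varepsilon_1$ small in terms of $k,\beta,c$. Let $\check\nu$ be the image of $\nu$ under inversion, and put $\sigma=\nu*\check\nu$.

A proper closed connected subgroup $H$ is solvable, so it fixes a point $\zeta\in\PP^1(\mathbb C)$. For $1\le j\le k$, the measure $\sigma^{*j}$ is the law of a product $\gamma g$, where $\gamma$ has law $\nu$, the element $g$ is independent of $\gamma$, and both have norm at most $\delta^{-O(k\varepsilon_1)}$. If $\gamma g$ is within $\rho\le1$ of $H$, then
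\[
\dist(\gamma(g\zeta),\zeta)\le\delta^{-O(k\varepsilon_1)}\rho .
\]
Since $\nu$ is spread, conditioning on $g$ shows that this has probability at most $\delta^{-O(k\varepsilon_1)}\rho^\kappa\le\delta^{-\beta}\rho^\kappa$.

We may therefore apply Theorem~\ref{thm:flat} to $\sigma,\sigma^{*2},\sigma^{*4},\dots$ as long as the norm stays above $\delta^{-\alpha}$. The initial norm is $O(\delta^{-3/2})$, and convolution does not increase it. Using the symmetry of $\sigma$, we conclude that
\begin{equation}\label{eq:flat}
\|P_\delta*\sigma^{*k}\|_2\ll\delta^{-\alpha}.
\end{equation}

The hypotheses on $A,A'$ and the Cauchy--Schwarz inequality give
\[
\langle1_A*\sigma,1_A\rangle=\|1_A*\nu\|_2^2\ge\frac{\langle1_A*\nu,1_{A'}\rangle^2}{|A'|}\gg\delta^{3\varepsilon_1}|A| .
\]
Right convolution by $\sigma$ is a positive semidefinite operator on $L^2$. Jensen's inequality for its spectral measure gives
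\[
\langle1_A*\sigma^{*k},1_A\rangle\gg_k\delta^{3k\varepsilon_1}|A| .
\]
On the other hand $1_A\le1_{AU_\delta}*P_\delta$. By Young's inequality and \eqref{eq:flat},
\[
\langle1_A*\sigma^{*k},1_A\rangle\ll|AU_\delta|\,\delta^{-\alpha}|A|^{1/2}\ll\delta^{-\alpha-\varepsilon_1}|A|^{3/2}.
\]
Hence $|A|\gg_k\delta^{2\alpha+(6k+2)\varepsilon_1}$. If $(6k+2)\varepsilon_1<c/4$ and $\delta$ is small, this gives $|A|>\delta^c$. \qed

\section{Proof of Proposition~\ref{prop:small}}\label{sec:small}

Let $X[n]$ be the space of pairs $(\Lambda,\Lambda')$, where $\Lambda\in X$ and $\Lambda'\subset\Lambda$ is a sublattice with $\Lambda/\Lambda'\cong\ZZ/n\ZZ$. It is isomorphic to $G/\Gamma_0(n)$. Let $\mu_n$ be its invariant probability measure. We use two standard spectral estimates, in which all constants are absolute.

First, if $\phi\in L^2(X)$ has mean zero, then the bound for the norms of Hecke operators \cite{COU} gives
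\begin{equation}\label{eq:hecke}
\Big|\int_{X[n]}\phi(\Lambda)\,\overline{\phi(n^{-1/2}\Lambda')}\,d\mu_n\Big|\ll n^{-1/5}\|\phi\|_2^2 .
\end{equation}
Second, by Selberg's theorem \cite{Sel} (see also \cite[\S9.1]{Ven}), there is $c_0>0$ such that smooth functions $\phi,\psi$ of mean zero on $X[n]$ satisfy
\begin{equation}\label{eq:selberg}
|\langle\phi\circ g_\tau,\psi\rangle|\ll e^{-c_0\tau}\mathcal S(\phi)\mathcal S(\psi)\qquad(\tau\ge0).
\end{equation}
Here $\mathcal S$ is the sum of the $L^2(\mu_n)$-norms of the Lie derivatives up to a fixed order.

\begin{lem}\label{lem:walk}
There is $C_1=C_1(\theta)$ with the following property. Let $n_1\mid n_2\mid\dots\mid n_L=n$ be distinct positive integers, and define $\pi_i:X[n]\to X$ by $\pi_i(\Lambda,\Lambda')=n_i^{-1/2}(\Lambda'+n_i\Lambda)$. Suppose that $\Theta=L\mu_X(O)$ is at least $r^{-\theta}$ and exceeds a sufficiently large absolute constant. Put $w=C_1\log\Theta$ and
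\[
Y^-=\{z\in X[n]:\pi_i(z)\notin U_{r/2}O\text{ for all }i\}.
\]
Then for every $k\ge0$ the set $\mathcal B_k=\{z:g_{jw}z\in Y^-\text{ for }0\le j\le k\}$ has measure at most $\Theta^{-k/2}$.
\end{lem}

\begin{proof}
Let $Y=\{z:\pi_i(z)\notin O\text{ for all }i\}$, so that $U_{r/2}Y^-\subset Y$. Put $\phi=1_O-\mu_X(O)$. For $i<j$, the rescaled pair of the $i$th and $j$th sublattices defines an equivariant map $X[n]\to X[n_j/n_i]$, and $n_j/n_i\ge2^{j-i}$. So \eqref{eq:hecke} gives $\|\sum_i\phi\circ\pi_i\|_2^2\ll\Theta$. This sum equals $-\Theta$ on $Y$. Hence $\mu_n(Y)\ll1/\Theta$.

Put $\xi=r/10$. Choose a smooth probability density $\chi$ supported in $U_{10\xi}$, with $\chi\gg\xi^{-3}$ on $U_{5\xi}$ and with derivatives of order $j$ of size $O_j(\xi^{-3-j})$. Define
\[
P\psi(z)=\iint\psi(h''g_wh'z)\,\chi(h')\chi(h'')\,dh'\,dh'' .
\]
Both $P$ and its adjoint fix the constants. By \eqref{eq:selberg}, the norm of $P$ on functions of mean zero is $O(r^{-O(1)}e^{-c_0w})$. This is $O(1/\Theta)$ if $C_1$ is large in terms of $\theta$. Therefore
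\begin{equation}\label{eq:norm}
\|1_YP1_Y\|\le\mu_n(Y)+O(1/\Theta)\ll1/\Theta .
\end{equation}

Define $\psi_0=1_Y$, $\psi_{j+1}=1_YP\psi_j$ and
\[
F_j(z)=\frac1{2\xi}\int_{-\xi}^{\xi}1_{\mathcal B_j}(u(s)z)\,ds .
\]
We claim that there is an absolute constant $c_3>0$ with
\begin{equation}\label{eq:claim}
\psi_j(hz)\ge c_3^{\,j}F_j(z)\qquad\text{for all }z\in X[n],\ h\in U_\xi,\ j\ge0 .
\end{equation}
If $F_j(z)>0$, then $hz\in U_{3\xi}Y^-\subset Y$. This proves the case $j=0$, and it allows us to ignore the factor $1_Y$ in the inductive step.

In the integral defining $P\psi_j(hz)$, restrict to $h''\in U_{\xi/2}$ and $h'h=p\,u(s)$. Here $|s|\le2\xi$, and $p$ is lower triangular and within a small fixed multiple of $\xi$ of the identity. On this region both densities are $\gg\xi^{-3}$, and Haar measure in $h'$ is comparable to $dp\,ds$. Conjugation by $g_w$ contracts the lower left entry of $p$ and fixes its diagonal, so $h''g_wpg_{-w}\in U_\xi$. The inductive hypothesis gives
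\[
P\psi_j(hz)\gg\frac{c_3^{\,j}}{\xi}\int_{-2\xi}^{2\xi}F_j(g_wu(s)z)\,ds .
\]
Since $u(s')g_wu(s)=g_wu(s+e^{-w}s')$, the last integral is at least
\[
\int_{-\xi}^{\xi}1_{\mathcal B_j}(g_wu(s)z)\,ds\ge2\xi F_{j+1}(z).
\]
This proves \eqref{eq:claim}. Integrating it with $h=1$ and using \eqref{eq:norm}, we obtain
\[
\mu_n(\mathcal B_k)\le c_3^{-k}\int\psi_k\,d\mu_n\le c_3^{-k}\|1_YP1_Y\|^k\le\Theta^{-k/2}.\qedhere
\]
\end{proof}

We return to the setting of Section~\ref{sec:main}. Put $L=\lfloor N/(\sqrt K\log B)\rfloor$. Then $B^L=e^{o(N)}$, and
\[
\tfrac12\sqrt K\,r^{-\theta}\le\Theta=L\mu_X(O)\le N .
\]
In particular $\Theta\to\infty$, $r\ge N^{-1/\theta}$ and $w=C_1\log\Theta=O(\log N)$.

Let $x\in Z$ and write $m_a=D_j$, where $D_j$ belongs to the sequence attached to $x$. Since $a\le1-\ell$, condition (i) gives $D_{j+L}\le e^{aN}B^L\le e^N$. For $1\le i\le L$ put
\[
n_i=D_{j+i}/D_j,\qquad\Lambda_i=(\sigma_a^t)^{-1}\diag(1,n_i)\ZZ^2 .
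\]
In the chain $\ZZ^2\supset\Lambda_1\supset\dots\supset\Lambda_L$, each step has index at most $B$. A lattice has at most $B^2$ sublattices of index at most $B$, so there are at most $B^{2L}=e^{o(N)}$ possible chains. It suffices to bound the contribution of the points $x$ with one given chain. Let $n=n_L$ and $z_0=(\ZZ^2,\Lambda_L)\in X[n]$.

For such $x$ and $0\le\tau\le\ell N/2$,
\[
\pi_i\big(g_\tau y^t_a(x)z_0\big)=g_{tN+\tau}\,h(x,D_{j+i})\ZZ^2\in\Orb_N(x,\D).
\]
By (ii), this lattice is not in $U_rO$. Moreover $g_\tau U_\delta g_{-\tau}\subset U_{O(\delta^{1/2})}\subset U_{r/2}$. Therefore every $y\in U_\delta\,y^t_a(x)$ satisfies $yz_0\in\mathcal B_k$, where $k=\lfloor\ell N/(2w)\rfloor$.

On matrices of norm at most $e^{o(N)}$, the map $y\mapsto yz_0$ is at most $e^{o(N)}$-to-one. The stabilizer of $z_0$ has index at most $n^2=e^{o(N)}$ in $\Gamma$. Lemma~\ref{lem:walk} now gives
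\[
|U_\delta\,y^t_a(Z)|\le e^{o(N)}\Theta^{-k/2}=e^{-\ell N/(4C_1)+o(N)} .
\]
The proposition follows with $c=1/(5C_1)$. \qed

\begin{thebibliography}{99}

\bibitem{AKS} M. Ajtai, J. Koml\'os and E. Szemer\'edi, {\em Deterministic simulation in LOGSPACE,} Proc. 19th ACM Symposium on Theory of Computing (1987), 132--140.

\bibitem{AG} M. Aka and S. Gonen Cohen, {\em Equidistribution of Hecke neighbours and continued fraction patterns,} preprint, arXiv:2611.15558 (2026).

\bibitem{BPZ} D. Badziahin, V. Pavlenkov and E. Zorin, {\em Positive logarithmic Hausdorff measures of exceptional sets for the $p$-adic and $t$-adic Littlewood conjectures,} preprint, arXiv:2608.22078 (2026).

\bibitem{BV} D. Badziahin and S. Velani, {\em Multiplicatively badly approximable numbers and generalised Cantor sets,} Adv. Math. 228 (2011), 2766--2796.

\bibitem{BH} T. B\'enard and W. He, {\em Multislicing and effective equidistribution for random walks on some homogeneous spaces,} arXiv:2409.03300 (2024).

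\bibitem{BG} J. Bourgain and A. Gamburd, {\em On the spectral gap for finitely-generated subgroups of $\mathrm{SU}(2)$,} Invent. Math. 171 (2008), 83--121.

\bibitem{BL} J. Bourgain and E. Lindenstrauss, {\em Entropy of quantum limits,} Comm. Math. Phys. 233 (2003), 153--171.

\bibitem{BLMV} J. Bourgain, E. Lindenstrauss, P. Michel and A. Venkatesh, {\em Some effective results for $\times a\times b$,} Ergodic Theory Dynam. Systems 29 (2009), 1705--1722.

\bibitem{BISG} R. Boutonnet, A. Ioana and A. Salehi Golsefidy, {\em Local spectral gap in simple Lie groups and applications,} Invent. Math. 208 (2017), 715--802.

\bibitem{BHV} Y. Bugeaud, A. Haynes and S. Velani, {\em Metric considerations concerning the mixed Littlewood conjecture,} Int. J. Number Theory 7 (2011), 593--609.

\bibitem{COU} L. Clozel, H. Oh and E. Ullmo, {\em Hecke operators and equidistribution of Hecke points,} Invent. Math. 144 (2001), 327--351.

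\bibitem{EFS} M. Einsiedler, L. Fishman and U. Shapira, {\em Diophantine approximations on fractals,} Geom. Funct. Anal. 21 (2011), 14--35.

\bibitem{EKL} M. Einsiedler, A. Katok and E. Lindenstrauss, {\em Invariant measures and the set of exceptions to Littlewood's conjecture,} Ann. of Math. 164 (2006), 513--560.

\bibitem{EK} M. Einsiedler and D. Kleinbock, {\em Measure rigidity and $p$-adic Littlewood-type problems,} Compos. Math. 143 (2007), 689--702.

\bibitem{Kad} S. Kadyrov, {\em Exceptional sets in homogeneous spaces and Hausdorff dimension,} Dyn. Syst. 30 (2015), 149--157.

\bibitem{L} E. Lindenstrauss, {\em Invariant measures and arithmetic quantum unique ergodicity,} Ann. of Math. 163 (2006), 165--219.

\bibitem{LM} E. Lindenstrauss and A. Mohammadi, {\em Polynomial effective density in quotients of $\mathbb H^3$ and $\mathbb H^2\times\mathbb H^2$,} Invent. Math. 231 (2023), 1141--1237.

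\bibitem{MT} B. de Mathan and O. Teuli\'e, {\em Probl\`emes diophantiens simultan\'es,} Monatsh. Math. 143 (2004), 229--245.

\bibitem{dS} N. de Saxc\'e, {\em A product theorem in simple Lie groups,} Geom. Funct. Anal. 25 (2015), 915--941.

\bibitem{Sel} A. Selberg, {\em On the estimation of Fourier coefficients of modular forms,} Proc. Sympos. Pure Math. VIII, Amer. Math. Soc., 1965, 1--15.

\bibitem{ST} R. Shi and J. Tseng, {\em Simultaneous dense and nondense orbits and the space of lattices,} arXiv:1408.3572 (2014).

\bibitem{Ven} A. Venkatesh, {\em Sparse equidistribution problems, period bounds and subconvexity,} Ann. of Math. 172 (2010), 989--1094.

\end{thebibliography}
\end{document}
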